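# Hausdorff dimension of the chaotic directions in Novikov's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Rauzy gasket parametrises the chaotic plane sections of one particular triply periodic polyhedron. Novikov and Maltsev conjectured that, for a generic triply periodic function with more than one stability zone, the chaotic directions form a set of Hausdorff dimension strictly between 1 and 2. We prove the lower bound, in the stronger form that the dimension is at least $3/2$ for an open and dense set of such functions. The same bound holds for the surface $\cos x+\cos y+\cos z=0$. In these settings no iterated function system generating the chaotic directions is known. We show instead that the sections in some open set of directions are governed by a four-parameter lattice model, and that this model can be renormalised exactly.

## 1. Introduction

Let $F:\mathbb R^3\to\mathbb R$ be a smooth $\mathbb Z^3$-periodic function. Given $X=(B,e)$ with $0\ne B\in\mathbb R^3$ and $e\in\mathbb R$, a *section* is a set
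$$\{F=e\}\cap\Pi,\qquad \Pi=\{x:\langle B,x\rangle=t\}.$$
We call $t$ the *height* of $\Pi$. Novikov's problem [N] asks how the unbounded components of sections behave. These curves are the semiclassical trajectories of an electron with dispersion relation $F$ and energy $e$ in the magnetic field $B$.

Call $B$ *totally irrational* if its coordinates are linearly independent over $\mathbb Q$, and *rational* if it is parallel to an integer vector. The work of Zorich [Z] and Dynnikov [D1, D2] distinguishes two kinds of behaviour.

* A primitive vector $\ell\in\mathbb Z^3$, taken up to sign, is a *soul* of $F$ if there is a non-empty open set of pairs $(B,e)$ with the following property: whenever $B$ is totally irrational, some section has an unbounded component inside a strip parallel to $\ell\times B$. The directions $B$ which occur form the *stability zone* of $\ell$.
* A pair $(B,e)$ is *chaotic* if $B$ is totally irrational, some section has an unbounded component, and no unbounded component of any section lies in a strip.

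Let $\mathcal C(F)\subset\mathbb{RP}^2$ be the set of directions which are chaotic at some level. Dynnikov [D2] showed that for generic $F$ either one zone covers $\mathbb{RP}^2$, so that $\mathcal C(F)$ is empty, or there are infinitely many zones. Novikov and Maltsev [MN] conjectured that in the second case
$$1<\dim_{\mathrm H}\mathcal C(F)<2 .$$

De Leo's computations [DL] support the conjecture. The rigorous evidence comes from a piecewise linear example, for which De Leo and Dynnikov [DD] identified the relevant set of directions with the Rauzy gasket. Avila, Hubert and Skripchenko [AHS] proved that the gasket has dimension less than 2, and Gutiérrez-Romo and Matheus [GM] that it has dimension greater than 1. Jurga [J], and independently Jiao, Li, Pan and Xu [LPX, JLPX], then showed that its dimension equals its affinity dimension. The latter authors deduced the lower bound $3/2$.

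All of this depends on the gasket being the attractor of three projective maps. For a smooth $F$, the heights of the saddles of the sections are additional parameters, and they vary nonlinearly with $B$. No iterated function system on the plane of directions is then known, so even the recent general theorems of [LPTX, LPZ] do not apply. To our knowledge, the inequality $\dim_{\mathrm H}\mathcal C(F)>1$ has not been established for any open set of smooth functions, or for any analytic function. Our main result is the lower half of the conjecture.

**Theorem 1.1.** *There is an open and dense set $\mathcal U\subset C^\infty(\mathbb T^3)$ such that every $F\in\mathcal U$ with more than one stability zone satisfies*
$$\dim_{\mathrm H}\mathcal C(F)\ge \tfrac32 .$$

The standard example in the subject has symmetries and is not generic, but the method applies to it as well.

**Theorem 1.2.** *The directions which are chaotic for the surface $\cos x+\cos y+\cos z=0$ form a set of Hausdorff dimension at least $3/2$.*

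Both results follow from a local criterion. It concerns a configuration of saddles which we call a *junction* (Definition 2.8), and which one may picture as a point where two stability zones touch.

**Theorem 1.3.** *Suppose $F$ has a junction which is non-resonant or symmetric. Then $\dim_{\mathrm H}\mathcal C(\widetilde F)\ge3/2$ for all $\widetilde F$ in a neighbourhood of $F$. In the symmetric case, the bound for $F$ itself holds for the directions which are chaotic at level $0$.*

We do not address the upper half of the conjecture, and we do not expect $3/2$ to be sharp. Genericity in Theorem 1.1 is among all smooth functions, not within a symmetry class.

The exponent arises as follows. Along an edge of a stability zone we find about $Q^2$ disjoint spikes, of length $Q^{-1}$ and width $Q^{-2}$, each containing an edge of another zone. The same geometry occurs along the sides of the Rauzy gasket (compare [JLPX]). The difficulties are to find a first edge for a general $F$, and to keep the additional parameters under control through infinitely many generations.

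Several ingredients have antecedents. Our lattice model is a quasiperiodic, classical version of the Chalker–Coddington network [CC], and is related to Meester's percolation models defined by rotations [Me]. Its renormalisation is in the spirit of Dynnikov's genus three examples [D1] and Cheung's trees of slits [Ch].

§2 contains preliminaries. In §3 we show that a generic function with two souls has a non-resonant junction. In §4 we describe the sections near a junction by the lattice model, which we renormalise in §5. In §6 we construct a set of infinitely renormalisable parameters of dimension at least $3/2$. The three theorems are deduced in §7. None of the results on Novikov's problem quoted above is used in the proofs.

## 2. Preliminaries

We write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$. The letters $c,C$ denote positive constants which may change from line to line. We take $|B|=1$ except where we use homogeneity in $B$.

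### 2.1. Barriers

A closed strip in a plane orthogonal to $B$ is a *barrier* if every path in the plane joining its two sides meets $\{F=e\}$. Being a barrier is a closed condition on the strip and on $(B,e)$. A regular curve of a section cannot cross a barrier, since otherwise a nearby parallel path would cross it while avoiding $\{F=e\}$.

**Lemma 2.1.** *Let $B$ be totally irrational, and suppose an unbounded component $K$ of a section lies in a strip parallel to $v$. Then there is $W$ such that, in every plane orthogonal to $B$, every strip of width $W$ parallel to $v$ is a barrier.*

*Proof.* Suppose $K$ is within distance $R$ of a line parallel to $v$. Let $\mathcal K$ be the set of $x\in\mathbb R^3$ for which the strip of half-width $R+1$ about $x+\mathbb Rv$ is a barrier. This set is closed and invariant under $\mathbb Z^3+\mathbb Rv$.

Take points $x_j$ on the line, tending to infinity in a direction in which $K$ is unbounded, with $x_j\to x$ modulo $\mathbb Z^3$. If $x\notin\mathcal K$, a translate of a crossing path would disconnect $K$ near $x_j$ for large $j$. So $\mathcal K\ne\emptyset$.

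Since $v$ is not rational, the closure of $\mathbb Z^3+\mathbb Rv$ contains a rational plane $V\ni v$, and $V\neq B^\perp$. The set $x+V+\mathbb Z^3\subset\mathcal K$ meets every plane orthogonal to $B$ in equally spaced lines parallel to $v$. ∎

Call a primitive vector $\ell$ a *barrier vector* of $F$ if there are $W$ and a non-empty open set of pairs $(B,e)$, with $B\nparallel\ell$, for which $\{|\langle\ell,x\rangle|\le W\}$ is a barrier in every plane orthogonal to $B$.

**Lemma 2.2.** *Every soul is a barrier vector. The set of $F$ which have a given barrier vector is open.*

*Proof.* The first claim follows from Lemma 2.1 and Baire's theorem, since the barrier condition is closed for each $W$. For the second, suppose a strip is a barrier for $F$ at the levels $e\pm2\epsilon$, and $\sup|\widetilde F-F|<\epsilon$. By the intermediate value theorem it is a barrier for $\widetilde F$ at every level within $\epsilon$ of $e$. ∎

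### 2.2. Directions orthogonal to an integer vector

Fix a primitive $n\in\mathbb Z^3$ and consider pairs $X=(B,e)$ with $B\perp n$. In $\mathbb R^3/\mathbb Zn$, the planes orthogonal to $B$ become cylinders. Within a cylinder:

* a *leaf* is a component of $\{F=e\}$, and it is *essential* if it separates the two ends;
* a *loop* is a non-contractible simple closed curve which avoids $\{F=e\}$;
* an *essential region* is a component of $\{F\ne e\}$ which contains a loop.

Let $\Omega_\pm(X)$ be the set of $x\in\mathbb R^3$ which are joined to $x+n$ by a path in $\{\pm(F-e)>0\}$ lying in a plane orthogonal to $B$. This is the lift of the union of the essential regions of sign $\pm$. The condition $x\in\Omega_\pm(X)$ is open in $(x,X)$.

We say that the sign $\pm$ *carries* $m\in\mathbb Z^3\setminus\mathbb Zn$ if some path in $\Omega_\pm(X)$ joins a point $x$ to $x+m$. We then also say that it carries the plane $\operatorname{span}(n,m)$. This is an open condition on $X$.

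**Lemma 2.3.** *Suppose a sign carries a plane $V$ at $X$. Let $X'=(B',e')$ be close to $X$, with $\langle B',n\rangle\ne0$. Then every plane $\Pi\perp B'$ contains a curve on which $F-e'$ has that sign, which stays within bounded distance of the line $\Pi\cap V$, and which tends to both ends of this line.*

*Proof.* Extend the path from $x$ to $x+m$ periodically. By compactness, its points $y$ are joined to $y+n$ by paths $\gamma_y\subset y+B^\perp$ of bounded diameter on which $|F-e|\geq c$. Write $\beta=\langle B',n\rangle$, and let $\rho(y)$ be the orthogonal projection to $\Pi$ of a point of $y+\mathbb Zn$ closest to $\Pi$.

If $y+jn$ is within $2|\beta|$ of $\Pi$, then all of $\gamma_y+jn$ is close to $\Pi$. So $F-e'$ has the required sign on its projection. As $y$ moves, $\rho(y)$ moves continuously except for jumps between consecutive values of $j$, and these projected paths bridge the jumps. ∎

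Two curves as in Lemma 2.3 which follow different directions must meet. Applying the lemma with a generic $B'$ close to $B$ gives the following.

**Corollary 2.4.** *Let $B\perp n,n'$ and $e'\le e$. Suppose $+$ carries $V$ at $(B,e)$ with respect to $n$, and $-$ carries $V'$ at $(B,e')$ with respect to $n'$. Then $V=V'$.*

Call $X$ *tame* if every point lies strictly between two loops of its cylinder. Loops persist in nearby cylinders and can be translated by $\mathbb Z^3$. Hence if $B$ is not rational, one loop suffices for tameness. If $B$ is rational, it suffices that every cylinder contains a loop.

By compactness, tameness is an open condition, and the two loops can be chosen within bounded distance of the point, locally uniformly in $X$. In particular the leaves have bounded diameter. The paths from $x$ to $x+n$ in the definition of $\Omega_\pm$ can also be taken of bounded diameter modulo $n$: if such a path reaches one of the two loops, we go round that loop and return.

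### 2.3. The graph of essential leaves

Let $F$ be a Morse function. A *tangency* at $X$ is a point $x\in\mathbb T^3$ with $F(x)=e$ and $\nabla F(x)\in\mathbb RB$. Its *weight* is 2 if $\nabla F(x)=0$, and 1 otherwise. The weight of a set is the sum of the weights of its tangencies.

In this subsection we assume that every tangency is a singularity of type $A_1$, $A_2$ or $A_3$ of the restriction of $F$ to its plane. There are then finitely many tangencies, and near each of them the section is a point, an arc or a cross.

**Lemma 2.5.** *If $X$ is tame, there is a finite graph $\Gamma(X)$ in the torus $\mathbb R^3/(\mathbb Rn+\mathbb Z^3)$, possibly with circle components, which has the following properties.*

1. *Its edges parametrise the regular essential leaves, preserving heights. Its vertices correspond to the singular essential leaves.*
2. *The faces of its lift to the plane correspond equivariantly to the components of $\Omega_+(X)$ and $\Omega_-(X)$. The two sides of an edge have opposite signs.*
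3. *A vertex of weight $k$ has even valence, at most $k+2$.*

*Proof.* Choose linear coordinates $(t,\xi,\vartheta)$ in which $t$ is the height and $n=(0,0,1)$. For an essential leaf or loop $L$, let $\xi_-(L)$ be the area of the left unbounded component of its complement, measured relative to the half-cylinder $\{\xi<0\}$. Define $\xi_+(L)\geq\xi_-(L)$ in the same way, using the complement of the right unbounded component. Let the lifted graph be the union of the sets
$$\{t\}\times[\xi_-(L),\xi_+(L)]$$
over all essential leaves. These sets are disjoint, and in each cylinder they are ordered as the leaves are. A regular leaf gives a point. A singular leaf gives a segment, which we regard as a vertex.

A regular leaf lies in an annulus of regular leaves, along which $\xi_\pm$ vary continuously. A singular leaf $L$ has a neighbourhood in $\{F=e\}$ consisting of $L$ and finitely many such annuli. The essential ones give arcs ending on the segment of $L$, and there are none if $L$ is inessential. Compactness now gives a finite graph satisfying (1).

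A point $(t,\xi)$ off the graph lies in a gap between essential leaves of height $t$, and so determines an essential region. A loop in this region has its coordinate $\xi_\pm$ in the same gap. The loop persists at nearby heights, and the graph is closed. It follows that the component of $\Omega_\pm$ is locally constant on a face, and that the face is locally constant on $\Omega_\pm$. Since $F-e$ changes sign across a regular leaf, we obtain (2), and valences are even.

For (3), suppose first that $L$ contains no critical point of $F$. A neighbourhood of $L$ in $\{F=e\}$ bounded by regular leaves is a connected surface of Euler characteristic $\chi(L)\ge-k$. It therefore has at most $k+2$ boundary curves. If $L$ contains conical points of $\{F=e\}$, first replace each by a thin neck. Each replacement lowers the Euler characteristic by one, which the weight accounts for. ∎

Let $\mathbb L$ be the diagonal square lattice. It has vertex set $\mathbb Z^2\cup(\mathbb Z+\frac12)^2$, and edges from $v$ to $v+(\pm\frac12,\pm\frac12)$.

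**Lemma 2.6.** *Let $\Gamma$ be a finite graph in a 2-torus, with valences at most 4, whose faces have signs which alternate across every edge. Suppose no face contains a non-contractible closed curve. Then $\Gamma$ has at least two vertices of valence 4. If it has exactly two, they lie in a component $\Gamma_0$ which, after suppressing vertices of valence 2, is mapped to $\mathbb L/\mathbb Z^2$ by a homeomorphism of the torus.*

*Proof.* If every component lay in a disc or an annulus, some face would contain a non-contractible curve. So some component $\Gamma_0$ cuts the torus into discs, and these inherit alternating signs. By Euler's formula, the number of discs equals the number of vertices of valence 4 in $\Gamma_0$. Both signs occur, so this number is at least two.

If it is two, join the centre of the positive disc to itself through each of the two vertices. We obtain a graph with one vertex and two edges whose complement is a disc. This is the standard cell decomposition of the torus, and $\Gamma_0$ is its medial graph. ∎

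### 2.4. Generic functions and junctions

Two tangencies belong to the same *class* if they have lifts in a common plane orthogonal to $B$. A tangency of type $A_1$ is *non-degenerate*.

To a class of weight 2 at $X_0=(B_0,e_0)$ which consists of non-degenerate tangencies we associate a smooth function $d(X)$, defined for all $X$ near $X_0$. If the class consists of two points, their coplanar lifts move smoothly with $X$, and $d$ is the difference of their heights. If it consists of one critical point, $d=e-e_0$.

**Lemma 2.7.** *For $F$ in a residual set $\mathcal G\subset C^\infty(\mathbb T^3)$, the function $F$ is Morse with distinct critical values. Moreover, for every primitive $n$ the following hold on the surface of pairs $X=(B,e)$ with $B\perp n$.*

1. *Every tangency has type $A_1$, $A_2$ or $A_3$. For almost every $X$, all classes have weight 1.*
2. *The sum over classes of (weight $-\,1$) is at most 2, and at most 1 if $B$ is rational. In the case of equality, all tangencies are non-degenerate.*
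3. *If there are two classes of weight 2, their functions $d_1,d_2$ are local coordinates on the surface and satisfy $\partial_ed_j\ne0$. The difference of heights between the two classes is not in $\langle B,\mathbb Q^3\rangle$.*

*Proof.* Consider $(B,e)$ together with points $x_1,\dots,x_k\in\mathbb R^3$ which are distinct modulo $\mathbb Z^3$. There are $3k+2$ variables, and the requirement that the $x_i$ be tangencies consists of $3k$ conditions on the jets of $F$. Each of the following is one further condition:

* $\langle B,x_i-x_j-\rho\rangle=0$ for a given $\rho\in\mathbb Q^3$, where the pairs $\{i,j\}$ used form a forest;
* $B$ is a given rational direction;
* $\nabla F(x_i)=0$;
* $\nabla F(x_i)=\nabla F(x_j)\neq0$;
* the tangency $x_i$ is degenerate. Here type $A_3$ counts as two conditions, and anything worse as at least three.

These conditions are independent, because the points and the jets at them vary freely. There are countably many such systems. By the multijet transversality theorem [GG], for $F$ in a residual set each system is cut out transversally. Thus one further condition defines a curve, two hold only at transverse isolated solutions, and three never hold together.

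Finally, if $\nabla F(x_i)=\lambda_iB$ with $\lambda_i\neq0$, the height of $x_i$ has $e$-derivative $1/\lambda_i$. So $\partial_ed=0$ is the fourth condition in the list. All the assertions follow. ∎

**Definition 2.8.** Let $F$ be Morse. A *junction* consists of a primitive $n$ and a pair $X_0=(B_0,e_0)$, with $B_0\perp n$ and $B_0$ not rational, such that:

* **(J1)** all tangencies are non-degenerate, two classes have weight 2, and the others have weight 1;
* **(J2)** $X_0$ is tame, and neither sign carries any vector;
* **(J3)** $\partial_ed_1,\partial_ed_2\ne0$, and $(\beta,d_1,d_2)$ are local coordinates on $S^2\times\mathbb R$ at $X_0$, where $\beta=\langle B,n\rangle$.

The junction is *non-resonant* if the difference of heights between the two classes is not in $\langle B_0,\mathbb Q^3\rangle$. It is *symmetric* if $e_0=0$ and $F(x+\omega)\equiv-F(x)$ for some $\omega\in\frac12\mathbb Z^3$.

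## 3. Existence of junctions

**Proposition 3.1.** *If $F\in\mathcal G$ has two non-parallel barrier vectors, then it has a non-resonant junction.*

We leave a stability zone along a rational line through its soul. Along such a line the periodic leaves have a definite total measure. This prevents them from disappearing in the limit, so the exit point can be analysed using the finite graph of Lemma 2.5.

For a primitive $n\perp\ell$, let $S(\ell,n)$ be the set of directions $B\perp n$, with $B\nparallel\ell$, such that both signs carry $\ell^\perp$ at $(B,e)$ for some $e$. It is an open subset of the punctured projective line $\mathbb P(n^\perp)\setminus\{\ell\}$.

**Lemma 3.2.** *Under the hypothesis of Proposition 3.1, some set $S(\ell,n)$ has a boundary point $B_0\nparallel\ell$.*

*Proof.* Let $\ell,\ell'$ be the barrier vectors. Rational lines through $\ell$ are dense. So we can choose $n\perp\ell$, with $\langle n,\ell'\rangle\ne0$, such that the open set in the definition of the barrier vector $\ell$ contains a pair $X$ with $B\perp n$. We may assume that $B$ is not rational and that all classes have weight 1.

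In a cylinder without tangencies, a compact part of the 1-manifold $\{F=e\}$ separates the ends. It must contain an essential circle, and there are loops next to this circle. So $X$ is tame, and $\Gamma(X)$ is a disjoint union of circles and points.

By Lemma 2.3 and the barriers, every vector carried by either sign lies in $\ell^\perp$. Hence some circle of $\Gamma(X)$ is non-contractible, since otherwise one sign would carry every vector. The faces on its two sides show that both signs carry $\ell^\perp$. Thus $S(\ell,n)\ne\emptyset$.

In the same way $S(\ell',n')\ne\emptyset$ for some $n'\perp\ell'$ with $\langle n',\ell\rangle\ne0$. The direction $n\times n'$ lies on both punctured lines. By Corollary 2.4 it does not belong to both sets. So one of the two sets is a non-empty proper open subset of its punctured line. ∎

Fix such $\ell,n,B_0$. Choose $X_k=(B_k,e_k)\to X_0=(B_0,e_0)$ such that both signs carry $\ell^\perp$ at $X_k$. We may assume that $B_k$ is not rational and that all classes at $X_k$ have weight 1. Since carrying is an open condition, Corollary 2.4 shows that
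$$\text{no plane other than }\ell^\perp\text{ is carried at }X_0. \tag{3.1}$$

**Lemma 3.3.** *The pair $X_0$ is tame.*

*Proof.* We first find one loop. Since $F$ is Morse, the area of any level surface inside a ball of radius $\rho\leq1$ is at most $C\rho^2$. We measure families of leaves in $\mathbb T^3$ by the transverse measure $|dt|$. By the coarea formula, the integral of their lengths is at most the area they occupy.

Both signs carry $\ell^\perp$ at $X_k$, so $\Gamma(X_k)$ contains a circle whose class $m$ lies in $\ell^\perp\setminus\mathbb Rn$. As $B_0\nparallel\ell$, we have $|\langle B_k,m\rangle|\ge c$. The regular essential leaves at $X_k$ therefore have measure at least $c$. By the area bound, there is $R$ such that those of length at most $R$ have measure at least $c/2$.

A leaf which passes within $\rho$ of a tangency of $X_0$ has length at least $\rho$ in the ball of radius $2\rho$ about it. Such leaves therefore have measure $O(\rho)$. Fix a small $\rho$. For every $k$ we then find an essential leaf of length at most $R$ which stays $\rho$ away from these tangencies. A subsequence converges to a regular essential leaf at $X_0$, and next to it there is a loop. If $B_0$ is not rational, we are done.

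Suppose $B_0$ is rational, so that the planes project to a circle of 2-tori in $\mathbb T^3$. By (3.1), no component of $\{F\ne e_0\}$ in such a torus contains closed curves of two independent classes. So in each torus, the non-contractible simple closed curves which avoid $\{F=e_0\}$ all have the same class up to sign. This class is locally constant in the height.

Call a torus exceptional if it has no such curves. By Lemma 2.6, applied to its level set, and Lemma 2.7(2), at most one torus is exceptional. The other tori form a connected family, and we have found a loop, so their class is $\pm n$.

In an exceptional torus the level set would contain a copy of $\mathbb L/\mathbb Z^2$ whose vertices are non-degenerate saddles with $\nabla F\ne0$. Both saddles are resolved in opposite ways above and below this height. One pair of opposite resolutions of $\mathbb L/\mathbb Z^2$ produces regions containing two independent classes. The other pair produces curves of two different classes. Neither is compatible with the class being $\pm n$ on both sides. Hence every cylinder contains a loop, and $X_0$ is tame. ∎

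*Proof of Proposition 3.1.* We claim that neither sign carries a vector at $X_0$. Suppose that $+$ does. By (3.1) it carries $\ell^\perp$, and it still does so at $(B_0,e_0+\epsilon)$ for small $\epsilon>0$.

By tameness, each $x\in\Omega_-(X_k)$ is joined to $x+n$ by a path in $\{F<e_k\}\cap(x+B_k^\perp)$ of uniformly bounded diameter modulo $n$. Projecting this path to $x+B_0^\perp$ shows that
$$\Omega_-(X_k)\subset\Omega_-(B_0,e_0+\epsilon)$$
for large $k$. So both signs carry $\ell^\perp$ at $(B_0,e_0+\epsilon)$. This is impossible, since $B_0\notin S(\ell,n)$. The other sign is treated in the same way, which proves (J2).

By Lemmas 2.5(3) and 2.7(2), all valences in $\Gamma(X_0)$ are at most 4. By (J2) and Lemma 2.6, at least two vertices have valence 4, and each of them has weight at least 2. Lemma 2.7(2) now shows that they lie in distinct classes of weight exactly 2, that $B_0$ is not rational, and that (J1) holds. Lemma 2.7(3) gives (J3) and non-resonance. ∎

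## 4. From junctions to networks

Given $\alpha,\gamma,a\in\mathbb R$, define phases on the vertices of $\mathbb L$ by
$$y(i,j)=i\alpha+j\gamma,\qquad y(i+\tfrac12,j+\tfrac12)=i\alpha+j\gamma+a\qquad(i,j\in\mathbb Z).$$
Let $0<p<1$ and $\theta\in\mathbb R$. Call a vertex $v$ *vertical* if $\|y(v)-\theta\|<p/2$, and *horizontal* otherwise.

* At a vertical vertex we join the two left edges, and we join the two right edges.
* At a horizontal vertex we join the two upper edges, and we join the two lower edges.

This divides the edges of $\mathbb L$ into *paths*. We call the result the *network* $\mathcal N(\alpha,\gamma,a,p;\theta)$.

**Proposition 4.1.** *Let $(n,X_0)$ be a junction. There are a basis $m_1,m_2,n$ of $\mathbb Z^3$ and smooth functions $e(B),w(B),h(B)$ near $B_0$, homogeneous of degrees $0,1,1$, with the following properties. Put*
$$\alpha=\frac{\langle B,m_1\rangle}{\beta},\qquad\gamma=\frac{\langle B,m_2\rangle}{\beta},\qquad a=\frac{h(B)}\beta,\qquad p=\frac{w(B)}\beta. \tag{4.1}$$

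1. *We have $w(B_0)=0$ and $dw_{B_0}|_{n^\perp}\ne0$. The number $h(B_0)$ is a difference of heights between the two classes of weight 2.*
2. *Suppose $0<w(B)<\beta$. Identify the plane of height $t$ with $\mathbb R^3/\mathbb Rn=\mathbb Rm_1\oplus\mathbb Rm_2$. For almost every $t$, each path of $\mathcal N(\alpha,\gamma,a,p;\theta)$ is within uniformly bounded Hausdorff distance of a regular curve of the section at level $e(B)$. Here $\theta=t/\beta+\mathrm{const}$.*
3. *If the junction is symmetric, then $e(B)\equiv0$ and $2a-\alpha-\gamma$ is an integer constant.*
4. *Statement (2) also holds for every $\widetilde F$ close to $F$, on a fixed neighbourhood of $B_0$, with functions close to $e,w,h$ in $C^2$.*

*Proof.* By Lemmas 2.5 and 2.6, a component of the lifted graph $\Gamma(X_0)$ is a subdivided copy of $\mathbb L$. Choose $m_1,m_2$ so that they act on it as the translations by $(1,0)$ and $(0,1)$. We may assume that the positive faces lie to the left and right of the integer vertices. They then lie above and below the half-integer vertices.

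*Step 1: cutting the surface into pieces.* We work in $\mathbb R^3/\mathbb Zn$ and make all choices equivariantly. Choose one regular leaf on each edge of the subdivided graph. Each vertex leaf then lies in a compact *piece* of $\{F=e_0\}$ which contains no other tangencies. The piece is bounded by the two or four chosen leaves, which we call its *ports*, and by some regular inessential leaves.

Let $X$ be close to $X_0$, where $B$ need not be orthogonal to $n$. The inessential boundary leaves persist as closed leaves. Near a port, choose a map $\vartheta$ to $\mathbb R/\mathbb Z$ which restricts to a diffeomorphism on the port and whose lift satisfies $\vartheta(x+n)=\vartheta(x)+1$. Then $\langle B,x\rangle-\beta\vartheta$ is a well-defined real function. Its level curve in $\{F=e\}$ continues the port to the parameter $X$. These curves bound a perturbed piece.

For $\beta>0$, the height is a map from the piece to $\mathbb R/\beta\mathbb Z$, and it is a diffeomorphism on each port. Suppose $t$ is not the height of a tangency in the piece. Its fibre is then a compact 1-manifold with exactly one endpoint on each port. So it defines a *pairing* of the ports, which is locally constant in $(X,t)$. For a piece with two ports there is only one pairing.

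Orient the sections by $\nabla F\times B$. On an essential leaf, the direction of travel around $n$ is determined by which side is positive. Along a section, $\langle B,x\rangle-\beta\vartheta$ decreases exactly when $\vartheta$ increases. Hence the sections cross the ports in the direction given by orienting the graph with the positive faces on one fixed side.

In particular, entering and leaving ports alternate around a vertex of $\mathbb L$. The pairing there therefore joins adjacent ports, and is either vertical or horizontal. The pieces are bounded in $\mathbb R^3/\mathbb Rn$, so the sections follow the resulting paths in $\mathbb L$ within bounded distance. It remains to determine the pairings at the vertices $v_1=(0,0)$ and $v_2=(\frac12,\frac12)$.

*Step 2: both pairings occur.* Let $X^\pm=(B_0,e_0\pm\epsilon)$ with $\epsilon>0$ small. At $X^+$, the piece of $v_j$ contains either no tangency or two tangencies of weight 1 at different heights. This follows from (J3), or from the Morse lemma if the vertex contains a critical point of $F$. By Lemma 2.5(3), the ports are joined in pairs by two arcs of $\Gamma(X^+)$. Applying Step 1 along these arcs shows that the same pairing holds near $X^+$ for $\beta>0$.

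Ports joined by an arc border the same component of $\Omega_+(X^+)\subset\Omega_+(X_0)$. On the other hand, the two positive faces of $\mathbb L$ at $v_j$ are distinct. So near $X^+$ the pairing is vertical at $v_1$ and horizontal at $v_2$. The same argument with $\Omega_-$ gives the opposite pairings near $X^-$.

*Step 3: the pairing is decided by an interval.* Suppose the vertex $v_j$ contains two saddles, with heights $h_j(X)$ and $h_j(X)+d_j(X)$. For $\beta>0$ put
$$k(X,t)=\Big\lfloor\frac{t-h_j}\beta\Big\rfloor-\Big\lfloor\frac{t-h_j-d_j}\beta\Big\rfloor .$$
Restrict $X$ to a neighbourhood of $X_0$ which is convex in the coordinates of (J3). For each integer $k$, the region
$$0<t-h_j<\beta,\qquad -k\beta<t-h_j-d_j<(1-k)\beta$$
is convex in the coordinates $(\beta,d_1,d_2,t-h_j)$. So the pairing is a function of $k(X,t)$ alone.

By Step 2 this function is not constant. Choose consecutive values $k_j,k_j+1$ between which it changes in the same sense as it does between $X^-$ and $X^+$. When $k_j\beta<d_j<(k_j+1)\beta$, the two saddle heights cut $\mathbb R/\beta\mathbb Z$ into two arcs, on which $k$ takes these two values. Thus:

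> If $0<w_j<\beta$, the pairing at $v_j$ is vertical exactly when $t$ lies in the arc of $\mathbb R/\beta\mathbb Z$ with length $w_j$ and centre $c_j$.

Here $w_j$ is either $d_j-k_j\beta$ or $(k_j+1)\beta-d_j$. The centre $c_j$ is smooth near $X_0$, where it equals the height of the vertex. By our choice of $k_j$,
$$\partial_ew_1>0>\partial_ew_2 .$$

Suppose instead that $v_j$ contains a critical point of $F$. By the Morse lemma with parameters, its piece has no tangencies on one side of $e_0$. On the other side, at the level $e=e_0\pm\varrho^2$, it has two. Their heights are $T(B,\varrho)$ and $T(B,-\varrho)$, where $T$ is smooth and $\partial_\varrho T>0$.

We then use $\varrho$ in place of $e$, and replace $d_j$ by $T(B,\varrho)-T(B,-\varrho)$. By (J3), $(\beta,d_1,d_2)$ are still local coordinates. The pairing is constant on the side without tangencies. It equals the pairing for $k=0$, as one sees by crossing $e_0$ at a height which avoids the critical point. So the displayed statement holds again, with some $k_j\ge0$. In this case $\partial_\varrho w_j\ne0$, while the other width has zero $\varrho$-derivative at $X_0$.

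*Step 4: choosing the level.* In all cases, the implicit function theorem solves $w_1=w_2$ for the level as a smooth function $e(B)$. At this level put $w=w_1=w_2$ and $h=c_2-c_1$, and extend homogeneously. Since $(\beta,w_1,w_2)$ are local coordinates, (1) holds. Translation by $im_1+jm_2$ adds $\beta(i\alpha+j\gamma)$ to all heights. So Step 3 gives (2), with $\theta=(t-c_1)/\beta$.

For (3), translation by $\omega$ induces an automorphism of $\mathbb L$ which commutes with $\mathbb Z^2$ and reverses the signs of the faces. It is therefore a translation by a half-integer vector. After changing $\omega$ by an integer vector, it maps $v_1$ to $v_2$, and $2\omega=m_1+m_2+\kappa n$ with $\kappa\in\mathbb Z$. Make the choices at $v_2$ by translating those at $v_1$. Then
$$w_2(B,e)=w_1(B,-e),\qquad c_2(B,e)=c_1(B,-e)+\langle B,\omega\rangle .$$
Hence $e(B)=0$ and $2a=\alpha+\gamma+\kappa$.

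Finally, the pieces, the saddle heights and the local coordinates persist when $F$ is perturbed. The pairing is still a function of $k$. By local constancy it takes the same values at $k_j$ and $k_j+1$ as before. This gives (4). ∎

## 5. Renormalisation of networks

Let $P,I,J,Q$ be integers with $Q\ge1$ and $\gcd(P,Q)=1$. Fix $\bar P$ with $P\bar P\equiv1\pmod Q$. Put
$$\sigma=Q\alpha-P,\qquad\tau=\frac1{Q\sigma},\qquad D=Q\gamma-I,\qquad A=Qa-J-\frac\sigma2 .$$
We will assume that
$$0<Q\sigma\le\tfrac18,\qquad|D|\le\tfrac14,\qquad A,\ A-D\in[\tfrac14,\tfrac34]. \tag{5.1}$$
Define new parameters by
$$\alpha'=\tau(Q\gamma-I)-\frac{\bar PI}Q,\quad\gamma'=\tau+\frac{\bar P}Q,\quad a'=\tau(Qa-J)-\frac{\bar PJ}Q,\quad p'=1-\frac p\sigma. \tag{5.2}$$

**Lemma 5.1.** *Suppose (5.1) holds and $0<p'<1$. For all but countably many $\theta$, the network $\mathcal N(\alpha,\gamma,a,p;\theta)$ is a subdivision of $\mathcal N(\alpha',\gamma',a',p';\theta/\sigma+\frac12)$, in the following sense.*

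*The new edges are segments of old paths, each of at least two old edges. They partition the old edges, and they are joined as the new network prescribes. The inclusion of the new vertices among the old ones differs by a bounded amount from the linear map*
$$(1,0)\mapsto(-D/\sigma,1),\qquad(0,1)\mapsto(-1/\sigma,0). \tag{5.3}$$

*Proof.* Call a vertex *marked* if $\|y(v)-\theta\|<\sigma/2$. Since $p<\sigma$, every vertical vertex is marked. The edges between two adjacent rows of $\mathbb L$ form a zigzag line. The marked vertices of the two rows cut this line into segments of paths, and these segments will be the new edges.

To find the order of the marked vertices, consider pairs $(v,u)$ with $u\in y(v)+\mathbb Z$. The map
$$(v,u)\mapsto(v+(Q,0),\,u+\sigma)$$
acts on these pairs. For all but countably many $\theta$, each orbit contains exactly one pair with $|u-\theta|<\sigma/2$. So the orbits correspond to the marked vertices. Let $x$ be the first coordinate of $v$. Then $\zeta=Qu-\sigma x$ is constant on orbits.

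Write $u=y(v)+k$. A direct computation gives
$$\begin{aligned}
v&=(i,j): & \zeta&=jD+j', & j'&=jI+Pi+Qk,\\
v&=(i+\tfrac12,j+\tfrac12): & \zeta&=jD+A+j', & j'&=jI+J+Pi+Qk.
\end{aligned}$$
Label the orbit by $(j,j')$ in the first case, and by $(j+\frac12,j'+\frac12)$ in the second. As $\gcd(P,Q)=1$, this is a bijection from the marked vertices to the vertices of $\mathbb L$.

The values of $\zeta$ in adjacent rows interlace. The gaps are $A$ and $1-A$, or else $A-D$ and $1-(A-D)$, so all gaps are at least $\frac14$. At a marked vertex,
$$|\sigma x+\zeta-Q\theta|<Q\sigma/2\le\tfrac1{16}.$$
Hence, along each zigzag line, the order by $x$ is the reverse of the order by $\zeta$. Consecutive marked vertices are at horizontal distance at least $1/(8\sigma)\ge1$. It follows that the new edges join exactly the vertices with adjacent labels, and that (5.3) holds.

The old direction "up" is the new direction "right", and the old "left" is the new "up". So a marked vertex is vertical in the new lattice exactly when it is horizontal in the old one. This means $p/2\le|u-\theta|<\sigma/2$. Apart from the case of equality, which we exclude, it is equivalent to
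$$\Big\|\frac u\sigma-\frac\theta\sigma-\frac12\Big\|<\frac{p'}2 .$$
The new phase is therefore $u/\sigma=\tau\zeta+x/Q$ modulo 1. In the two cases above we have $i\equiv\bar P(j'-jI)$ and $i\equiv\bar P(j'-jI-J)$ modulo $Q$, respectively. Substituting, and using $\tau\sigma/2=1/(2Q)$, gives (5.2). ∎

We will also need the fact that, under (5.1),
$$2a-\alpha-\gamma\in\mathbb Z\quad\Longrightarrow\quad2a'-\alpha'-\gamma'\in\mathbb Z. \tag{5.4}$$
Indeed, if $2a-\alpha-\gamma=\kappa$, then $2A-D=P+\kappa Q+I-2J$. This is an integer in $[\frac12,\frac32]$, so it equals 1. It follows that $2a'-\alpha'-\gamma'=(1-P\bar P)/Q-\kappa\bar P$.

Call $(\alpha,\gamma,a,p)$ *infinitely renormalisable* if Lemma 5.1 can be applied to it infinitely many times in succession.

**Lemma 5.2.** *Let $(\alpha,\gamma,a,p)$ be infinitely renormalisable. For all but countably many $\theta$, every path of the network is infinite, and no non-zero linear functional on $\mathbb R^2$ has uniformly bounded oscillation on the paths.*

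*Proof.* Every path is a union of edges of the $k$th network, and each of these has length at least $2^k$. So no path is closed.

Let $L_k$ be the composition of the first $k$ maps (5.3). Put $u_k=|L_k(1,0)|/|\det L_k|$ and $u_k'=|L_k(0,1)|/|\det L_k|$. The map (5.3) has determinant $1/\sigma$, so
$$u_{k+1}\le|D|u_k+\sigma u_k'\le\tfrac14(u_k+u_k'),\qquad u_{k+1}'=u_k .$$
Hence $u_k,u_k'\to0$.

Suppose a functional $\varphi$ of norm one has oscillation at most $W$ on every path. Adjacent vertices of the $k$th network lie on a common path. Summing along a long row or column, and dividing by its length, gives $|\varphi(L_k(1,0))|\le2W$ and $|\varphi(L_k(0,1))|\le2W$. Expanding $\det L_k$ in an orthonormal frame adapted to $\varphi$, we obtain $1\le2W(u_k+u_k')$. This fails for large $k$. ∎

## 6. Infinitely renormalisable parameters

A *family* is a pair of $C^2$ functions $a,p$ of $z=(\alpha,\gamma)$. Its *slope* at a point is the vector of partial derivatives $(a_\alpha,a_\gamma,p_\alpha,p_\gamma)$.

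* A slope is *non-resonant* if $p_\alpha$, $p_\gamma$ and $a_\alpha p_\gamma-a_\gamma p_\alpha$ are linearly independent over $\mathbb Q$.
* A slope is *symmetric* if $a_\alpha=a_\gamma=\frac12$ and $p_\alpha,p_\gamma$ are linearly independent over $\mathbb Q$.
* A family is *symmetric* if $2a-\alpha-\gamma$ is an integer constant.

Let $\mathcal R(a,p)$ be the set of $z$ for which $(z,a(z),p(z))$ is infinitely renormalisable.

**Theorem 6.1.** *Let $g$ be a non-resonant slope. Suppose the slope of a family at a zero $z_0$ of $p$ is sufficiently close to $g$. Then $\dim_{\mathrm H}\mathcal R\ge3/2$ for this family, and for every family sufficiently $C^2$-close to it near $z_0$. The same holds if $g$ and the given family are both symmetric.*

The slopes could degenerate under repeated renormalisation. To prevent this, we single out one slope which can be reproduced as accurately as we wish, using only the pigeonhole principle. We then reach that slope in two preliminary steps.

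### 6.1. Good families and their children

Fix a family and integers $P,I,J,Q$, and put $z=(P/Q,I/Q)$. The coordinates $(s,\tau)$, where $s=\tau D$, differ from $(\alpha',\gamma')$ by a translation. The old coordinates are recovered by
$$(\alpha,\gamma)=\psi(s,\tau)=z+\Big(\frac1{Q^2\tau},\frac s{Q\tau}\Big).$$
Thus (5.2) defines a new family
$$a'=\tau(Q\,a\circ\psi-J)+\mathrm{const},\qquad p'=1-Q\tau\,p\circ\psi,$$
which we call a *child*.

Let $N$ bound the second derivatives of $a$ and $p$. On the region $|s|\le4$, $50\le\tau\le200$, the map $\psi-z$ has $C^2$ norm $O(1/Q)$. Taylor's theorem gives
$$\begin{aligned}
a'&=s\,a_\gamma(z)+\tau\,(Qa(z)-J)+\mathrm{const}+O_{C^2}(N/Q),\\
p'&=1-s\,p_\gamma(z)-\tau\,Qp(z)-p_\alpha(z)/Q+O_{C^2}(N/Q).
\end{aligned} \tag{6.1}$$

Put $\delta=1/100$. Call a family *$(\epsilon,N)$-good* if:

* it is defined on a closed axis-parallel square of side 2, and $p$ vanishes at the centre;
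* each component of its slope is everywhere within $\epsilon$ of the corresponding component of $(\frac12,\frac12,\delta,-\delta)$;
* its second derivatives are bounded by $N$.

**Lemma 6.2.** *Suppose $\epsilon\le\delta/10$, that the slope at $z$ and $N$ are at most $cQ$ for a small absolute constant $c$, and that $Q\geq1/c$. Suppose also that*
$$|a_\gamma(z)-\tfrac12|,\quad|p_\gamma(z)+\delta|,\quad|Qa(z)-J-\tfrac12|,\quad|Qp(z)-\delta|\ \le\ \epsilon .$$
*Then the child is $(\epsilon+CN/Q,\,CN/Q)$-good on a square $S'$ centred at $(s,\tau)=(2,\tau_0)$, where $90\le\tau_0\le115$. On $\psi(S')$, condition (5.1) holds and*
$$0<p<2\delta/Q,\qquad0<\alpha-P/Q<2\delta/Q^2. \tag{6.2}$$

*Proof.* By (6.1), $p'(2,\cdot)$ has a zero $\tau_0$ in the stated range, and the derivatives are as claimed. On $S'$ we have $Q\sigma=1/\tau$ and $D=s/\tau\in[0.008,0.034]$. Also $A$ is within $0.03$ of $\frac12$. This gives (5.1). Since $|p'|\le3\delta$ on $S'$, the identities $p\circ\psi=(1-p')/(Q\tau)$ and $\alpha-P/Q=1/(Q^2\tau)$ give (6.2). ∎

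**Lemma 6.3.** *Let $\eta>0$ be small and $T\ge\exp(C\eta^{-5})$. Consider an $(\epsilon,N)$-good family on a square $S$, with $NT\le\eta$ and $\epsilon+C\eta\le\delta/10$. Then there are $Q_0\in[c\eta^2T,T]$ and at least $T^2\exp(-C\eta^{-5})$ children, with $Q\in[Q_0,2Q_0]$, such that:*

1. *each child is $(\epsilon+C\eta,\,CN/Q_0)$-good and satisfies the conclusions of Lemma 6.2;*
2. *the sets $\psi(S')$ lie in $S$, at distance at least $1/5$ from its boundary, and their projections to the $\alpha$-axis are $1/(5Q_0^2)$-separated.*

*Proof.* Translating $\alpha$ by an integer does not change the networks. So we may assume that the centre $(\alpha_0,\gamma_0)$ of $S$ has $|\alpha_0|\le\frac12$. Write the affine approximations at the centre as $p_1\alpha+p_2\gamma+p_0$ and $a_1\alpha+a_2\gamma+a_0$, and put
$$\omega_1=p_1/p_2,\qquad\omega_2=p_0/p_2,\qquad\omega_3=a_1-a_2\omega_1,\qquad\omega_4=a_0-a_2\omega_2 .$$
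Suppose $Q\le T$, $0<P/Q\le1/20$, and
$$\|(P-1)\omega_1\|,\quad\|(P-1)\omega_3\|,\quad\|Q\omega_2\|,\quad\|Q\omega_4\|\ \le\ \eta. \tag{6.3}$$
Choose the integer $I=-(P-1)\omega_1-Q\omega_2+\iota$ with $|\iota|\le2\eta$. Then
$$\begin{aligned}
p_1P+p_2I+p_0Q&=p_1+p_2\iota,\\
a_1P+a_2I+a_0Q&=a_1+(P-1)\omega_3+Q\omega_4+a_2\iota .
\end{aligned}$$
For large $Q$, the first identity places both coordinates of $z$ within $0.7$ of those of the centre. Since $QN\le\eta$, we get $Qp(z)=p_1+O(\eta)$, and $Qa(z)-J=a_1+O(\eta)$ for a suitable $J$. Now $|p_1-\delta|\le\epsilon$ and $|a_1-\frac12|\le\epsilon$. So Lemma 6.2 applies whenever $\gcd(P,Q)=1$.

It remains to count coprime solutions of (6.3). Given two real numbers, the pigeonhole principle provides at least $\eta^2Y/4-1$ integers in $[1,Y]$ whose products with both numbers are within $\eta$ of $\mathbb Z$. So there are at least $\eta^2T/10$ admissible values $Q\in[\eta^2T/8,T]$.

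Put $Z=\lceil200\eta^{-4}\rceil$ and $Y=\lfloor\eta^2T/(200\,Z!)\rfloor$. There are at least $\eta^2Y/5$ admissible values $P=1+Z!\,x$ with $1\le x\le Y$, and they satisfy $P/Q\le1/20$. A common prime factor of such $P$ and $Q$ exceeds $Z$. Hence the number of pairs which are not coprime is at most
$$\sum_{Z<q\le T}\Big(\frac Yq+1\Big)\frac Tq\le\frac{YT}Z+T\log T\le\frac{\eta^4YT}{100}.$$
This leaves at least $\eta^4YT/100$ pairs. We keep those in the most popular dyadic range of $Q$, which gives the stated count. Distinct fractions $P/Q$ in this range differ by at least $1/(4Q_0^2)$, so (2) follows from (6.2). ∎

### 6.2. The dimension estimate

**Proposition 6.4.** *There is $N_0>0$ such that $\dim_{\mathrm H}\mathcal R\ge3/2$ for every $(\delta/20,N_0)$-good family.*

*Proof.* Take $\eta_k=c_0k^{-2}$ with $c_0$ small, and then $T_k=\exp(C_0k^{11})$ with $C_0$ large. Construct generation $k$ by applying Lemma 6.3, with parameters $\eta_k$ and $T_k$, to each family of generation $k-1$.

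The errors $C\eta_k$ have sum less than $\delta/20$. The second derivatives in generation $k-1$ are at most
$$N_0\prod_{j<k}\frac{C}{\eta_j^2T_j}.$$
If $N_0$ is small, this is at most $\eta_k/T_k$ for every $k$. So the construction continues indefinitely. After discarding some children, each family of generation $k-1$ has exactly $M_k=T_k^{2-o(1)}$ children.

A family of generation $k$ comes with an embedding $\Psi=\psi_1\circ\dots\circ\psi_k$ of its square into the original square. Call the image a *cell*. The cells are nested, and those of one generation are disjoint. Let $K$ be the limit set, and let $\mu$ be the probability measure on $K$ which gives equal mass to the cells of each generation. At a point of $K$, condition (5.1) holds at every step, and $0<p<1$ in every generation by (6.2). Thus $K\subset\mathcal R$.

Let $E\subset K$ have small diameter $r$. We estimate the number of cells which meet $E$ in two ranges of generations.

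*First range.* We have $|(D\psi_j)^{-1}|\le CT_j^2$. By Lemma 6.3(2), each child is at distance at least $cT_j^{-2}$ from the other children and from the boundary of its parent square. It follows that $E$ meets only one cell of generation $k$, provided that
$$r<\prod_{j\le k}cT_j^{-2}. \tag{6.4}$$

*Second range.* On a square of generation $k\ge1$, let $u$ be the second coordinate of $\Psi$. We claim that
$$\frac\delta2\le-\frac{u_\gamma}{u_\alpha}\le4\delta,\qquad|u_\alpha|\ge\rho_k:=\prod_{j\le k}cT_j^{-1}. \tag{6.5}$$
Indeed, for $u'=u\circ\psi$ we have
$$u'_s=\frac{u_\gamma}{Q\tau},\qquad-\frac{u'_\tau}{u'_s}=\frac s\tau+\frac{u_\alpha}{u_\gamma Q\tau}.$$
Since $s/\tau\in[0.008,0.034]$ and $Q$ is large, (6.5) follows by induction, starting from $u=\gamma$.

Now suppose $r\le\rho_k/T_{k+1}$. Take two points of $E$ in a common cell of generation $k$, and let $(\Delta\alpha,\Delta\gamma)$ be their difference in the coordinates of its square. Both points lie in children. So (6.2) and the bounds on the slope give $|\Delta\gamma|\le2|\Delta\alpha|+3/Q_0$. Integrating (6.5) along the segment between them, we get
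$$r\ge\rho_k\big(|\Delta\alpha|-4\delta|\Delta\gamma|\big)\ge\rho_k\big(\tfrac12|\Delta\alpha|-1/Q_0\big).$$
Hence $|\Delta\alpha|\le4/Q_0$. By Lemma 6.3(2), $E$ meets at most $CT_{k+1}$ children of this cell.

*Conclusion.* Put $\Lambda_k=T_1\cdots T_k$. Let $k$ be maximal subject to (6.4), and let $k'$ be maximal subject to $r\le\rho_{k'}$. Since $\log\Lambda_{k+1}/\log\Lambda_k\to1$ and $k=o(\log\Lambda_k)$, as $r\to0$ we have
$$\Lambda_k=r^{-1/2+o(1)},\qquad\Lambda_{k'}=r^{-1+o(1)}.$$
Therefore
$$\mu(E)\le\prod_{j\le k}\frac1{M_j}\prod_{k<j\le k'}\frac{CT_j}{M_j}=\Lambda_k^{-1}\Lambda_{k'}^{-1+o(1)}=r^{3/2-o(1)}.$$
The mass distribution principle gives $\dim_{\mathrm H}K\ge3/2$. ∎

### 6.3. Proof of Theorem 6.1

**Lemma 6.5.** *Let $g$ be a non-resonant slope, let $x,y\in\mathbb R$, and let $\eta>0$. Suppose the slope of a family at a zero $z_0$ of $p$ is sufficiently close to $g$, in terms of $g,x,y,\eta$. Then there are $P,I,J,Q$, with $\gcd(P,Q)=1$, with $Q$ arbitrarily large and $z=(P/Q,I/Q)$ arbitrarily close to $z_0$, such that*
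$$|Qp(z)-x|<\eta,\qquad|Qa(z)-J-y|<\eta .$$
*If $g$ and the family are symmetric, the same holds for $y=\frac12$.*

*Proof.* Write $g=(a_1,a_2,p_1,p_2)$. The group
$$\{(p_1i+p_2i',\ a_1i+a_2i'):i,i'\in\mathbb Z\}$$
is dense in $\mathbb R\times\mathbb R/\mathbb Z$. To see this, suppose a character $(\lambda,k)\in\mathbb R\times\mathbb Z$ vanishes on it, so that $\lambda p_j+ka_j=k_j\in\mathbb Z$ for $j=1,2$. Then $k(a_1p_2-a_2p_1)=k_1p_2-k_2p_1$. Non-resonance gives $k=k_1=k_2=0$, and then $\lambda=0$.

Moving $z_0$ slightly along the curve $p=0$, we may assume that its first coordinate is not an integer. Let $Q$ be a large prime, and let $(P_0,I_0)$ be an integer point nearest to $Qz_0$. Then $Qp(P_0/Q,I_0/Q)$ is bounded in terms of $g$.

Choose a finite set of pairs $(i,i')$, independent of the family and of $Q$, whose image is $\eta/2$-dense in a sufficiently large bounded part of $\mathbb R\times\mathbb R/\mathbb Z$. Adding $(i,i')$ to $(P_0,I_0)$ changes $(Qp(z),Qa(z))$ by the corresponding group element, up to an error less than $\eta/2$. One of these pairs therefore gives the required inequalities. For large $Q$, the resulting $P$ is not divisible by $Q$.

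In the symmetric case $Qa(z)\in\frac12\mathbb Z$, and the group is dense in $\mathbb R\times\{0,\frac12\}$. The same argument applies. ∎

*Proof of Theorem 6.1.* Write $g=(a_1,a_2,p_1,p_2)$. Choose $(x,y)$ within $\delta/100$ of $(\delta,\frac12)$ so that
$$g'=(a_2,\ y,\ -p_2,\ -x)$$
is non-resonant. In the symmetric case, take $y=\frac12$ and choose $x$ so that $g'$ is symmetric.

Apply Lemma 6.5 with target $(x,y)$, small $\eta$ and large $Q$. By (6.1), the function $p'$ of the child has a zero near $(s,\tau)=(0,1/x)$, and the slope there is as close to $g'$ as we wish. Condition (5.1) holds near this zero. In the symmetric case the child is symmetric, by (5.4).

Apply Lemma 6.5 to the child, now with target $(\delta,\frac12)$ and very large $Q$. By Lemma 6.2 we obtain a $(\delta/40,N_0/2)$-good family. If the original family is perturbed slightly in $C^2$, the same integers still give a $(\delta/20,N_0)$-good family.

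The two maps $\psi$ are diffeomorphisms onto their images. They send infinitely renormalisable points of the good family to infinitely renormalisable points of the original one. Proposition 6.4 completes the proof. ∎

## 7. Proofs of Theorems 1.1, 1.2 and 1.3

### 7.1. Proof of Theorem 1.3

Apply Proposition 4.1. The pair $(\alpha,\gamma)$ is an affine chart on the directions with $\beta>0$, so (4.1) defines a family. Let $\ell_1,\ell_2,\ell_3$ be the basis dual to $m_1,m_2,n$. By homogeneity, the slope of the family is
$$\big(dh(\ell_1),\ dh(\ell_2),\ dw(\ell_1),\ dw(\ell_2)\big).$$
As $B\to B_0$, it converges to a limit $g=(a_1,a_2,p_1,p_2)$.

Write $B_0=b_1\ell_1+b_2\ell_2$. Euler's identity gives
$$b_1p_1+b_2p_2=0,\qquad b_1a_1+b_2a_2=h(B_0).$$
By Proposition 4.1(1), there is therefore $\lambda\ne0$ such that
$$(p_1,\ p_2,\ a_1p_2-a_2p_1)=\lambda\,(-b_2,\ b_1,\ h(B_0)).$$
So $g$ is non-resonant if the junction is. If the junction is symmetric, then $g$ and the family are symmetric by Proposition 4.1(3).

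The curve $w=0$ crosses the line $\beta=0$ transversally at $B_0$. Hence $p$ has zeros with $\beta>0$ arbitrarily close to $B_0$, and Theorem 6.1 applies. It gives a set of directions, of dimension at least $3/2$, whose parameters are infinitely renormalisable. By Proposition 4.1(4), the same is true for every $\widetilde F$ close to $F$. Removing countably many lines, we may assume that these directions are totally irrational.

Let $B$ be such a direction. By Proposition 4.1(2) and Lemma 5.2, almost every section at level $e(B)$ has an unbounded component. Suppose an unbounded component of some section lay in a strip. By Lemma 2.1, all regular curves of all sections would then lie in parallel strips of bounded width. The same would hold for the paths of the network, contradicting Lemma 5.2. So $(B,e(B))$ is chaotic. In the symmetric case, $e(B)=0$ for $F$ itself. ∎

### 7.2. Proof of Theorem 1.1

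Let $\mathcal V$ be the set of functions with two non-parallel barrier vectors. By Lemma 2.2, it is open and contains every function with more than one stability zone. Let $\mathcal O$ be the interior of the set of $F$ with $\dim_{\mathrm H}\mathcal C(F)\ge3/2$. By Proposition 3.1 and Theorem 1.3, $\mathcal O$ contains $\mathcal G\cap\mathcal V$, which is dense in $\mathcal V$. The set
$$\mathcal U=\mathcal O\cup\big(C^\infty(\mathbb T^3)\setminus\overline{\mathcal V}\big)$$
has the required properties. ∎

### 7.3. Proof of Theorem 1.2

Let $F=\cos x+\cos y+\cos z$, with period lattice $2\pi\mathbb Z^3$. It changes sign under translation by $\omega=(\pi,\pi,\pi)$. By Theorem 1.3 it suffices to find a junction at level $0$. We take $n=(0,2\pi,0)$ and $B_0=(b,0,1)$.

In the $(x,z)$-plane, the set $\cos x+\cos z\ge1$ consists of *positive ovals* centred at the points of $2\pi\mathbb Z^2$. Their translates by $(\pi,\pi)$ are the *negative ovals*. The oval at the origin has positively curved boundary, lies in $[-\frac\pi2,\frac\pi2]^2$, and contains $(0,\frac\pi2)$. Put
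$$H(b,e)=\max\{bx+z:\ \cos x+\cos z\ge1+e,\ |x|,|z|\le\pi\}.$$
Then $H(\frac12,0)>\frac\pi2$ and $H(1,0)<\pi$. So we can choose $b\in(\frac12,1)$ with $H(b,0)=\pi b$. The line $bx+z=\pi b$ is then tangent to the ovals centred at $(0,0)$ and $(2\pi,0)$.

*The number $b$ is irrational.* Write the first point of tangency as $(\pi-u,bu)$, where $\frac\pi2<u<\pi$. Then
$$\cos bu=1+\cos u,\qquad b\sin bu=\sin u .$$
Hence $U=2\cos u\in(-2,0)$ satisfies
$$(1-b^2)U^2-4b^2U-4=0. \tag{7.1}$$
Suppose $b=r/q$ in lowest terms. Then $\zeta=\exp(iu/q)$ satisfies $\zeta^r+\zeta^{-r}=2+\zeta^q+\zeta^{-q}$. So $\zeta$ is an algebraic unit, and $U$ is an algebraic integer. If $U$ is rational, then $U=-1$, and (7.1) gives $b=1$. Otherwise (7.1) is proportional to the minimal polynomial of $U$, which forces $q^2-r^2$ to divide 4. This is impossible for $0<r<q$.

*Condition (J1).* Tangencies occur where a line $bx+z=t$ touches a positive oval and $y=\pi$, or touches a negative oval and $y=0$. There are four of them in the torus, and all are non-degenerate of weight 1. By the choice of $b$, the two on the positive ovals lie in one class. The other two are their translates by $\omega$. These form a different class, since $\pi(b+1)\notin2\pi(b\mathbb Z+\mathbb Z)$.

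*Condition (J2).* The circles over the interiors of the ovals are loops, so $X_0$ is tame. A positive loop crosses $y=\pi$, so it passes over the interior of a positive oval. A positive region cannot pass over a negative oval.

The line $bx+z=t$ meets the interior of the oval at the origin exactly when $|t|<\pi b$. Follow such a line to the right.

* If $t\le(2b-1)\pi$, it meets the negative oval at $(\pi,-\pi)$.
* If $t>(2b-1)\pi$, it misses all the positive ovals centred on $x=2\pi$, and meets the negative oval at $(3\pi,-\pi)$.

In either case it meets a negative oval before any other positive oval. Thus each positive essential region lies over exactly one positive oval, and this oval is constant on each component of $\Omega_+(X_0)$. So $+$ carries no vector. By symmetry, neither does $-$.

*Condition (J3).* For $B=(b',0,1)$ we have
$$d_1(b',e)=2H(b',e)-2\pi b',\qquad d_2(b',e)=d_1(b',-e).$$
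At $(b,0)$ we have $\partial_ed_1<0$ and $\partial_{b'}d_1=-2u<0$. So $\partial_ed_2\ne0$ and the Jacobian of $(d_1,d_2)$ does not vanish.

Hence $(n,X_0)$ is a symmetric junction, and Theorem 1.3 applies. ∎
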